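\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\epsilon}{\varepsilon}

\title{Expansive Diffeomorphisms of Parallelizable Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which closed manifolds carry an expansive homeomorphism.
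We prove that every closed parallelizable manifold of dimension at least $60$
carries a smooth quasi-Anosov diffeomorphism isotopic to the identity.
Such a diffeomorphism is expansive, and so are all its $C^1$-small perturbations.
The proof starts from a gradient flow, reverses the order of the unstable dimensions
of its critical points, and removes the remaining tangencies by convex integration.
As a corollary, every closed hyperbolic manifold of large odd dimension has a finite cover
with an expansive diffeomorphism.
Also, in high dimensions expansivity puts no restriction on the fundamental group.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem of topological dynamics is to decide which spaces carry an expansive system.
A homeomorphism $f$ of a compact metric space is \emph{expansive} if, for some $r>0$,
any two different points are taken more than $r$ apart by some $f^j$, $j\in\Z$.
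Bowen and Walters \cite{BW} extended the notion to flows, and showed that $f$ is expansive
exactly when its suspension is.

In low dimensions this is a very restrictive property.
Using fields of cross sections, Artigue \cite{Ar} proved that a Peano continuum with an open set
homeomorphic to $\R^2$ has no expansive flow.
An expansive homeomorphism of a closed surface is conjugate to an Anosov or pseudo-Anosov map
\cite{Hi,Le89}, so it is never isotopic to the identity.
A closed three-manifold with an expansive flow has a fundamental group of exponential growth \cite{Pa}.
Under additional recurrence hypotheses, expansive homeomorphisms of three-manifolds are conjugate to
toral automorphisms \cite{Vi,ABP}. See \cite{LC} for a survey.
The classical examples in higher dimensions are Anosov diffeomorphisms, products,
and the maps obtained, after Franks and Robinson \cite{FR}, by gluing attractors derived from
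toral automorphisms; see also \cite{FRH}. In all of them the manifold comes with the dynamics.

The purpose of this article is to construct expansive systems on a manifold given in advance.
Recall that a diffeomorphism is \emph{quasi-Anosov} if no non-zero tangent vector has a bounded orbit.
By a theorem of Ma\~n\'e \cite{Ma}, these maps form the $C^1$-interior of the set of expansive
diffeomorphisms. In Theorem \ref{main} we prove:
\begin{quote}
every closed parallelizable manifold of dimension $n\geq 60$ admits a $C^\infty$ quasi-Anosov
diffeomorphism isotopic to the identity.
\end{quote}
This applies to closed hyperbolic manifolds, which have no Anosov diffeomorphisms \cite{Ya,GL},
and to manifolds with any finitely presented fundamental group.

To explain the construction, consider the time-one map of a gradient flow.
Its orbits go from a fixed point to another one of \emph{smaller} unstable dimension.
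Then stable and unstable manifolds meet along curves, and the map is not expansive.
In the example of \cite{FR} the wandering orbits go towards a \emph{larger} unstable dimension,
and there is room to avoid tangencies. We pass from the first situation to the second in three steps.
\begin{enumerate}
\item Each saddle is replaced by a hyperbolic set whose unstable dimension is any number
we like between $7$ and $n-7$. The sink and the source are replaced by solenoids,
together with more sets of this kind.
\item There are $n-1$ Morse indices and only $n-13$ available dimensions.
So we merge twelve pairs of consecutive Morse indices, each pair into one hyperbolic set
that contains the trajectories between them.
\item Now the unstable dimension increases along the orbits.
The parallelization gives a formal way to avoid all tangencies,
and convex integration realizes it.
\end{enumerate}

In Section \ref{secOrd} we carry out the last step; the result is Theorem \ref{thmFlat}.
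It relies on the quadratic forms of Lewowicz \cite{Le80} and on Gromov's convex integration \cite{Gr}.
In Section \ref{secInd} we carry out the first two steps. There we use the isotopy method of Smale
and Shub--Sullivan \cite{Sm73,SS} and a disjunction theorem of Hatcher and Quinn \cite{HQ}.
Toral solenoids of small codimension in Euclidean space were constructed in \cite{DLWY};
we need a framed version, which we prove.
In Section \ref{secExp} we obtain the main theorem and its corollaries.
We do not know if parallelizability can be dropped, and we have not tried to optimize the number $60$.

\section{Ordered diffeomorphisms}
\label{secOrd}

Let $M$ be a closed connected manifold of dimension $n\geq 3$ with a fixed parallelization.
Thus derivatives are maps into $\GL_n=\GL_n(\R)$.
The \emph{index} of a hyperbolic set is the rank of its unstable bundle, which we assume constant.
To avoid confusion, the Morse index of a critical point or a handle is called its \emph{degree}.

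In Section \ref{secCoc} we recall a criterion for quasi-hyperbolicity.
In Section \ref{secCI} we reduce the removal of tangencies to a problem about linear cocycles,
and in Section \ref{secFlat} we solve that problem.

\subsection{Cocycles}
\label{secCoc}

\begin{df}
A \emph{cocycle} over a diffeomorphism $f$, on a compact invariant set $\Lambda$, is a continuous map
$A\colon\Lambda\to\GL_n$. It acts on $\Lambda\times\R^n$ by $(x,v)\mapsto(f(x),A(x)v)$.
It is \emph{quasi-hyperbolic} if no non-zero vector has a bounded orbit.
\end{df}

The following is essentially from \cite{Le80}.

\begin{lem}
\label{lemQ}
A cocycle $A$ is quasi-hyperbolic if and only if there is a continuous field of quadratic forms $Q$
with $Q(Av)>Q(v)$ for all $v\neq0$.
In this case the vectors with bounded forward (resp.\ backward) orbit form a closed set,
and $Q$ is negative (resp.\ positive) on the non-zero ones.
\end{lem}

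\begin{proof}
If $Q$ exists then $Q(Av)-Q(v)\geq c|v|^2$ for some $c>0$.
So a half orbit on which $Q$ is bounded tends to zero.
Hence $v$ has bounded forward orbit if and only if $Q(A^jv)\leq0$ for all $j\geq0$,
and similarly for the past. All the statements about $Q$ follow.

Suppose that $A$ is quasi-hyperbolic. By compactness there is $N$ such that
$\max_{|j|\leq N}|A^jv|\geq2|v|$ for all $v$.
If we repeatedly move to the iterate realizing this maximum, we always move in the same direction.
Thus $\max(|A^Kv|,|A^{-K}v|)\geq2|v|$ for some $K$ and all $v$.
Take $Q(v)=\sum_{j=0}^{K-1}(|A^jv|^2-|A^{j-K}v|^2)$.
\end{proof}

\subsection{Removing tangencies}
\label{secCI}

\begin{df}
A diffeomorphism $f$ of $M$ is \emph{ordered} if there are hyperbolic sets $\Lambda_u$ of index $u$,
$0<u<n$, possibly empty, and a continuous $\ell\colon M\to\R$ such that $\ell=u$ on $\Lambda_u$ and
$\ell\circ f>\ell$ outside $\Lambda=\bigcup_u\Lambda_u$.
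\end{df}

\begin{rmk}
\label{rmkConley}
By Conley's theory \cite{Co}, $f$ is ordered if it has a Morse decomposition into hyperbolic sets
such that the index strictly increases along every connecting orbit.
We will also use that a Morse decomposition, with a given admissible partial order,
persists under $C^0$-small perturbations.
The new Morse sets are the maximal invariant sets in small neighborhoods of the old ones.
\end{rmk}

\begin{prop}
\label{propCI}
Let $f$ be ordered. Suppose that $Df$ is homotopic to a quasi-hyperbolic cocycle $A$ on $M$,
by a homotopy that is stationary near $\Lambda$.
Then $f$ is isotopic to a quasi-Anosov diffeomorphism.
\end{prop}

\begin{proof}
Write $A=B\circ Df$, where $B$ is an automorphism of $TM$.
An orbit spends a bounded time outside any given neighborhood of $\Lambda$.
So we can rescale and assume that $\det B=1$, also during the homotopy from the identity to $B$.
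Cover the support of this homotopy by charts $U$ so small that
\begin{equation}
\label{ecuU}
\sup_{f^{-1}(U)}\ell<\inf_U\ell,\qquad \sup_U\ell<\inf_{f(U)}\ell .
\end{equation}
An orbit visits such a chart at most once.
By a partition of unity, $B$ is a product of automorphisms close to the identity,
each supported in one chart.
The Lie algebra $\mathfrak{sl}_n$ has a basis of elements $v\otimes\xi$,
where $\xi$ is a linear form and $\xi(v)=0$.
By the inverse function theorem we obtain $B=T_r\cdots T_1$, where each factor has the form
$I+a(y)\,v\otimes\xi$ in the coordinates of one chart, with $a$ compactly supported.
We will absorb $T_1$ into $f$; the result then follows by induction on $r$.

Let $U$, $a$, $v$, $\xi$ correspond to $T_1$, and put $H=\ker\xi$.
For $y\in U$, let $\cU_y$ be the image under $Df$ of the space of vectors at $f^{-1}(y)$
with bounded backward $A$-orbit.
Let $\cS_y$ be the preimage under $T_r\cdots T_2$ of the space of vectors at $y$
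with bounded forward $A$-orbit. Then $T_1\cU_y\cap\cS_y=0$.
The orbit of $y$ goes from some $\Lambda_u$ to some $\Lambda_{u'}$ with $u<u'$,
and the form $Q$ of Lemma \ref{lemQ} has signature $(u,n-u)$ near $\Lambda_u$. Therefore
\[
\dim\cU_y+\dim\cS_y\leq u+(n-u')\leq n-1 .
\]
Define
\[
\Omega=\{(y,w)\in U\times H:(I+w\otimes\xi)\,\cU_y\cap\cS_y=0\}.
\]
This set is open by Lemma \ref{lemQ}, and it contains the section $y\mapsto a(y)v$.
If $\cU_y\subset H$ then its fiber $\Omega_y$ is $H$.
Otherwise write $\cU_y=\cU'\oplus\R e$ with $\cU'\subset H$ and $\xi(e)=1$.
Then $w\notin\Omega_y$ if and only if $e+w$ lies in $\cU'\oplus\cS_y$,
a space of dimension at most $n-2$.
So $H\setminus\Omega_y$ is empty or an affine subspace of codimension at least two in $H$.
In all cases $\Omega_y$ is connected and its convex hull is $H$.

Under these conditions, the basic lemma of convex integration \cite[2.4]{Gr}, \cite[Ch.~17]{EM}
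gives a smooth family of loops $w(y,\cdot)\colon\R/\Z\to\Omega_y$ with mean zero,
which vanish for $y$ outside a compact subset of $U$. Define
\[
h(y)=y+\frac1N\int_0^{N\xi(y)}w(y,\theta)\,d\theta .
\]
For $N$ large, $h$ preserves each hyperplane $\xi=\text{const}$ and is $C^1$-close to the identity on it.
So $h$ is a diffeomorphism isotopic to the identity.
Moreover $h(y)=y+O(1/N)$ and $Dh(y)=I+w(y,N\xi(y))\otimes\xi+O(1/N)$.
As $\cU$ and $\cS$ are closed, we have $Dh(\cU_y)\cap\cS_{h(y)}=0$ for all $y\in U$ if $N$ is large.

Let $f'=h\circ f$. It is ordered, with the same $\ell$ and $\Lambda$,
and \eqref{ecuU} still holds for all the charts.
Since orbits visit $U$ at most once, the last equality says that
$T_r\cdots T_2\circ Df'$ is quasi-hyperbolic over $f'$.
\end{proof}

\subsection{Flat hyperbolic sets}
\label{secFlat}

\begin{df}
A \emph{marking} of a cocycle is a homotopy to it from the constant map $I$.
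A marked hyperbolic cocycle of index $u$ is \emph{flat} if it can be deformed,
through marked hyperbolic cocycles, into one that is locally constant, marking included,
and has unstable space $\R^u\times0$ and stable space $0\times\R^{n-u}$.
An isotopy $f_s$ from the identity to $f$ gives the marking $Df_s$ of $Df$.
A hyperbolic set of $f$ is \emph{flat} if this marked cocycle is flat on it.
\end{df}

\begin{rmk}
\label{rmkFlat}
Flatness is not affected by a homotopy of the parallelization,
or by a null-homotopic change of frame.
The stable and unstable blocks of a hyperbolic cocycle can be deformed freely,
because multiplying them by suitable constants keeps the deformation hyperbolic.
Direct sums, squares and inverses of flat cocycles are flat.
Every zero-dimensional hyperbolic set is flat.
\end{rmk}

\begin{thm}
\label{thmFlat}
Let $f$ be an ordered diffeomorphism isotopic to the identity.
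If every $\Lambda_u$ is flat then $f$ is isotopic to a quasi-Anosov diffeomorphism.
\end{thm}

\begin{proof}
Let $R_u(\alpha)$ be the rotation by $\alpha$ in the coordinate plane $\langle e_u,e_{u+1}\rangle$.
The fundamental group of the Grassmannian of $u$-planes is $\Z/2$, generated by the half turn $R_u$.
Hence on $\Lambda_u$ the marked derivative can be deformed to $R_u(\pi\epsilon_u(x))D_u$,
with its obvious marking. Here $\epsilon_u\colon\Lambda_u\to\{0,1\}$ is locally constant,
and $D_u$ is a positive diagonal matrix that expands exactly $e_1,\dots,e_u$.
We first extend these cocycles to a quasi-hyperbolic marked cocycle on $M$.

For $1\leq u\leq n$ let $\chi_u$ be a continuous function of $\ell$, with values in $[0,1]$,
equal to $0$ for $\ell\leq u-2/3$ and to $1$ for $\ell\geq u-1/3$. Define
\[
t_u(x)=\sum_{j\leq0}\chi_u(f^j(x))-\sum_{j>0}\bigl(1-\chi_u(f^j(x))\bigr).
\]
Then $t_u\colon M\to[-\infty,\infty]$ is continuous and $t_u\circ f=t_u+1$.
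On an orbit going from $\Lambda_a$ to $\Lambda_b$ it is $+\infty$ if $u\leq a$,
it is $-\infty$ if $u>b$, and it is finite otherwise.
The compact sets $\{t_u\geq N,\ t_{u+1}\leq-N\}$ decrease to $\Lambda_u$.
Fix an integer $N$ so large that they are disjoint and $\epsilon_u$ extends to a locally constant
function on the $u$-th one.
Take a continuous $\beta$ with $\beta(t)=0$ for $t\leq0$ and $\beta(t)=1$ for $t\geq1/4$, and define
\[
\alpha_u=\pi\,\epsilon_u\,\beta(t_u-N)\,\beta(-t_{u+1}-N-\tfrac12),\qquad
A_1=\Bigl(\prod_uR_u(\alpha_u)\Bigr)\diag\bigl(e^{\tanh t_1},\dots,e^{\tanh t_n}\bigr).
\]
This cocycle is marked by scaling the angles and the exponents,
and on $\Lambda_u$ it has the form above.

Consider an orbit from $\Lambda_a$ to $\Lambda_b$, with $a<b$.
The finite $t_u$ are constant modulo $1$ along it.
If $\alpha_u\notin\pi\Z$ at some point of the orbit, then one of the following holds modulo $1$:
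\[
(\mathrm i_u)\quad t_u\in(0,\tfrac14),\qquad\qquad(\mathrm{ii}_u)\quad t_{u+1}\in(\tfrac14,\tfrac12).
\]
Now $(\mathrm i_a)$ and $(\mathrm{ii}_b)$ are false, and $(\mathrm{ii}_u)$ excludes $(\mathrm i_{u+1})$.
So there is $u\in[a,b]$ such that $\alpha_u\in\pi\Z$ along the whole orbit.
Then $A_1$ preserves the splitting $\R^u\times\R^{n-u}$ along it.
The first factor is expanded in the future because $u\leq b$,
and the second is expanded in the past because $u\geq a$. Thus $A_1$ is quasi-hyperbolic.

The space of paths in $\GL_n$ starting at $I$ is contractible.
Therefore the deformation given by flatness extends to a homotopy $A_s$ on $M$, from $A_0=Df$ to $A_1$,
with every $A_s$ hyperbolic on $\Lambda$.
The condition of Lemma \ref{lemQ} is open and convex in $Q$.
So there is a continuous family of forms $Q_s$ on $M$ such that $A_1$ increases $Q_1$ everywhere and
$A_s$ increases $Q_s$ on a fixed neighborhood $W$ of $\Lambda$.
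Take a continuous $\chi\colon M\to[0,1]$ equal to $0$ near $\Lambda$ and to $1$ outside $W\cap f(W)$,
and put
\[
\rho(x)=\max_{|j|\leq K}(1-|j|/K)\,\chi(f^j(x)).
\]
Then $\rho=0$ near $\Lambda$, $\rho=1$ outside $W\cap f(W)$, and $|\rho\circ f-\rho|\leq1/K$.
For $K$ large the cocycle $A(x)=A_{\rho(x)}(x)$ increases the form $Q_{\rho(x)}$,
so it is quasi-hyperbolic. Proposition \ref{propCI} applies to it.
\end{proof}

\section{Changing the index}
\label{secInd}

In this section we replace the critical points of a gradient flow by flat hyperbolic sets.
After some preliminaries in Section \ref{secHan}, we construct solenoids in Section \ref{secSol}.
They are used for saddles in Section \ref{secSad} and for sinks in Section \ref{secSink}.
In Section \ref{secMer} we merge two consecutive degrees.

\subsection{Models and handles}
\label{secHan}

\begin{df}
Let $L$ be a hyperbolic linear map of $\R^m$, diagonalizable with positive eigenvalues.
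A \emph{model} for $L$ is a diffeomorphism $g$ with a compactly supported isotopy $g_s$ from $L$ to $g$.
We denote by $\Lambda(g)$ the set of points with bounded orbit.
We mark $Dg$ by the path $L^s$ followed by $Dg_s$.
\end{df}

Conjugating by a homothety, we can make the support of a model as small as we wish.
Suppose that $f=f_0\times L$ near an isolated invariant set $\Lambda_0\times\{0\}$.
To \emph{insert} $g$ is to replace $f$ by $(z,y)\mapsto(f_0(z),g_{\rho(z)}(y))$,
where $\rho$ is a bump function equal to $1$ near $\Lambda_0$.
This is a $C^0$-small isotopy, and it replaces $\Lambda_0\times\{0\}$ by $\Lambda_0\times\Lambda(g)$.

A closed region $V$ is \emph{trapping} if $f(V)\subset\inte V$.
In a handle filtration we add a collar at each stage.
Suppose that the handles are attached in order of degree and that the first and last terms are trapping.
By general position, $f$ is then isotopic, relative to the first term,
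to a map for which all the terms are trapping.
We use the following form of Smale's isotopy theorem \cite{Sm73}, \cite[\S1]{SS}.
A \emph{horseshoe} is an isolated zero-dimensional hyperbolic set.

\begin{lem}
\label{lemFit}
Let $V\subset V'$ be consecutive terms of a trapping filtration of an $n$-manifold,
with $V'$ obtained from $V$ by attaching disjoint handles.
Suppose that the image of each core is transverse to the co-cores and only meets those of handles of
its own degree. After an isotopy that is stationary on $V$ and preserves the filtration,
the maximal invariant set of $V'\setminus V$ is a union of horseshoes,
one of index $k$ for each degree $k$, with no orbits from one to another.
It is empty if there are no intersection points.
\end{lem}

\begin{rmk}
\label{rmkProd}
The new map is $f$ composed with a strong expansion along the cores and contraction along the co-cores.
If $2\leq k\leq n-2$, we can first move the intersection points to prescribed positions,
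and make the germs of $f$ at them translations,
composed if necessary with a reflection in one core coordinate and in one co-core coordinate.
So, given $a<k$ and $b<n-k$, we can assume that $f=f_0\times L$ near the horseshoe,
where $L$ is $\mu$ on $\R^a$ and $\mu^{-1}$ on $\R^b$, for some $\mu\geq2$.
\end{rmk}

We also need the disjunction theorem of \cite{HQ}.

\begin{thm}
\label{thmHQ}
Let $P,P'$ be compact submanifolds of an $m$-manifold, each disjoint from the boundary of the other.
Suppose that their dimensions satisfy $2p+p'+3\leq2m$ and $p+2p'+3\leq2m$.
If $P$ can be moved off $P'$ by a homotopy fixing $\partial P$,
then it can be moved off $P'$ by an ambient isotopy fixing $\partial P$.
\end{thm}

\subsection{Solenoids}
\label{secSol}

Let $d\geq1$, $m=d+5$ and $N=\T^d\times D^5$, where $D^r$ denotes a cube.

\begin{prop}
\label{propSol}
There is an embedding $N\subset\R^m$ with the following property.
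For all $\mu\geq2$ and all integers $\lambda\geq2$, the map $y/\mu$ has a model $G_\lambda$ that sends
$N$ into its interior, covers the map $\theta\mapsto\lambda\theta$ of $\T^d$,
and contracts the fibers $D^5$.
The maximal invariant set of $N$ is flat of index $d$.
The change of frame that shows this is independent of $\lambda$.
\end{prop}

\begin{proof}
A \emph{framed embedding} between parallelized manifolds of the same dimension is an embedding
together with a homotopy from $I$ to its derivative.
Framed embeddings can be composed and multiplied. We write $\simeq$ for isotopy through them.

For $r\geq4$, any two framed embeddings $S^1\times D^{r-1}\to D^r$ are isotopic in this sense.
Indeed, their cores are isotopic, and the twisting of the tube is determined because
$\pi_1(\GL_{r-1})\cong\pi_1(\GL_r)$.
Since $\pi_2(\GL_r)=0$, the two homotopies then differ by an element of $\pi_1(\GL_r)$,
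which is absorbed by a full rotation of the target.

There is a framed embedding $S^1\times D^2\to D^3$: take a tube and twist it once if necessary.
Multiplying it by the identity we get framed embeddings
\[
j_a\colon\T^a\times D^{d+3-a}\times D^2\to\T^{a-1}\times D^{d+4-a}\times D^2,\qquad1\leq a\leq d,
\]
which do not involve $\theta_1,\dots,\theta_{a-1}$ or the coordinate $w\in D^2\subset\C$.
Embed $N$ by $j=j_1\cdots j_d$.
For $\epsilon$ small let $e_a$ be the embedding that replaces $(\theta_a,w)$ by
$(\lambda\theta_a,\frac12\exp(\mathrm i\theta_a)+\epsilon w)$ and keeps the other coordinates.
Its derivative is triangular with positive diagonal, so the straight path frames it.
It commutes with $j_{a+1},\dots,j_d$, which act on other coordinates,
and $j_ae_a\simeq j_a$ by the previous paragraph. Thus $je_a\simeq j$.
Let $e$ be $e_1\cdots e_d$ followed by a contraction of the factor $D^3$.
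Then $je\simeq j\simeq j/\mu$.

Extending this isotopy we get a model $G_\lambda$ with $G_\lambda j=je$.
In the null-homotopic frame $Dj$, the derivative of $G_\lambda$ on $N$ is $De$.
Since the isotopy is framed, the marking becomes the straight path from $I$ to $De$.
Shrinking the off-diagonal entries makes this marked cocycle constant.
\end{proof}

\begin{lem}
\label{lemBall}
A ball $D$ containing $N$ in its interior has a handle filtration
$N=D_1\subset\dots\subset D_{d+1}=D$, where $D_k$ is obtained from $D_{k-1}$ by attaching handles of
degree $k$, all boundary operators vanish, and $H_k(D_k,D_{k-1})\cong H_{k-1}(\T^d)$.
\end{lem}

\begin{proof}
The set $D\setminus N$ is simply connected.
Attach $d$ handles of degree $2$ inside it along generators of $\pi_1(\partial N)$, to get $D_2$.
The remaining cobordism and its two ends are simply connected.
Its relative homology is $H_{k-1}(\T^d)$ in each degree $k\geq3$ and zero in lower degrees, so it is free.
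As $m\geq6$, by Smale's theorem \cite{Sm62} it has a handle decomposition with as many handles of each
degree as the rank of the homology.
\end{proof}

We take $D$ large and make each $D_k$ trapping for the finitely many $G_\lambda$ in use.
Then $G_\lambda$ acts on $H_k(D_k,D_{k-1})$ as multiplication by $\lambda^{k-1}$.

\subsection{Saddles}
\label{secSad}

Creating a solenoid leaves other invariant sets in $D\setminus N$.
With one expanding direction at our disposal, we can make them cancel.

\begin{prop}
\label{propSad}
Let $d\geq1$ and $\mu\geq2$. The map of $\R\times\R^{d+6}$ that is $\mu$ on the first factor and
$\mu^{-1}$ on the second has a model $g$ such that $\Lambda(g)$ is a flat hyperbolic set of index $d+1$.
\end{prop}

\begin{proof}
Use coordinates $(x,v,y)\in\R\times\R\times\R^m$. Let $S=[-1,1]^2$ in the $(x,v)$-plane.
Take a model $h$ for $(\mu x,v/\mu)$, linear for $|x|\geq1$,
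that folds $S$ inside $\{|v|<1\}$ in a zigzag crossing $S$ exactly $2^{d+1}-1$ times,
so that $\Lambda(h)$ is the usual affine horseshoe.
The components of $S\cap h^{-1}(S)$ are strips on which $h$ alternately preserves and reverses the
direction of $x$. Accordingly they have sign $+1$ or $-1$, and the total sign is $1$.
So we can give the label $\lambda=2i$ to $\binom{d+1}i$ strips of sign $(-1)^{i-1}$,
for $i=1,\dots,d+1$. Since the difference of order $d+1$ of a polynomial of degree at most $d$ vanishes,
\begin{equation}
\label{ecuSum}
\sum_{i=1}^{d+1}(-1)^{i-1}\binom{d+1}i(2i)^r=0\qquad\text{for }1\leq r\leq d .
\end{equation}

Define $g(x,v,y)=(h(x,v),G_{x,v}(y))$. Here $G_{x,v}=G_\lambda$ near a strip with label $\lambda$,
and the isotopy of $G_\lambda$ is used to return to $y/\mu$ outside a slightly larger neighborhood of it.
For large $|y|$ we use the isotopy of $h$ to return to the linear map.
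Then $g$ is a model and $\Lambda(g)\subset S\times D$. The regions
\[
V_k=\{|x|\geq1\}\cup(S\times D_k),\qquad1\leq k\leq d+1,
\]
are trapping. By Proposition \ref{propSol}, the bounded orbits in $V_1$ form a hyperbolic set
of index $d+1$. It is flat, because after one change of frame the marked derivative can be made
constant over each strip.

It remains to remove the other bounded orbits, by isotopies that are stationary on $V_1$.
The region $V_k$ is obtained from $V_{k-1}$ by attaching handles of degree $k+1$.
The map $g$ acts on $H_{k+1}(V_k,V_{k-1})$ as multiplication by the sum \eqref{ecuSum} with $r=k-1$.
So the image of each core has intersection number zero with each co-core.
These discs have dimension at least three and lie in $V_k\setminus g(\inte V_{k-1})$.
This set is simply connected: $V_1$ has the homotopy type of the suspension of $\T^d$,
and $g(V_{k-1})$ is the union of $\{|x|\geq\mu\}$ and a thickened complex of codimension at least three.
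By the Whitney trick we can remove all the intersection points.
Now apply Lemma \ref{lemFit}, successively for $k=2,\dots,d+1$.
\end{proof}

\begin{df}
A hyperbolic set is \emph{straight} if its unstable bundle has a continuous frame in which the
derivative along this bundle is homotopic to a locally constant map.
\end{df}

\begin{prop}
\label{propShift}
Let $f$ be a diffeomorphism of $M$ isotopic to the identity, or a model.
Suppose that $f=f_0\times L$ near an isolated hyperbolic set $\Lambda_0\times\{0\}$,
where $L$ is the linear map of Proposition \ref{propSad} (resp.\ its inverse).
Suppose that either
\begin{enumerate}
\item $\dim\Lambda_0=0$, or
\item $\dim\Lambda_0\leq1$, and $\Lambda_0$ is straight for $f_0$, with stable rank $s\geq3$.
\end{enumerate}
Then inserting $g$ (resp.\ $g^{-1}$) replaces this set by a flat hyperbolic set,
and raises (resp.\ lowers) the index by $d$.
\end{prop}

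\begin{proof}
Only flatness needs a proof. Deform the parallelization so that, over $\Lambda_0$ times a small ball,
it consists of an unstable frame of $f_0$, a stable frame of $f_0$,
and the coordinate frame of the second factor. This is clearly possible in case (1).
In case (2) we use the unstable frame given by straightness.
The stable bundle is orientable, hence trivial,
and its frame can be twisted into the required homotopy class because $\pi_1(\GL_s)\cong\pi_1(\GL_n)$.

In this frame the unstable block of $Df_0$ is homotopic to a locally constant map.
So is the stable block, since $Df$ is null-homotopic.
After deforming both blocks, we can make the marking of $Df$ locally constant too,
because $\pi_2(\GL_n)=0$ and $\dim\Lambda_0\leq1$.
Up to a locally constant initial path, the new marked derivative is now the direct sum of a locally
constant cocycle and the marked derivative of $g^{\pm1}$. Hence it is flat.
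\end{proof}

\begin{rmk}
\label{rmkAny}
Together with Remark \ref{rmkProd}, this lets us give any index between $7$ and $n-7$ to a horseshoe
of Lemma \ref{lemFit} with $2\leq k\leq n-2$.
The same holds for a saddle at which the map is linear with eigenvalues $2$ and $1/2$.
\end{rmk}

\subsection{Sinks}
\label{secSink}

From now on $n\geq60$. To each degree $k$ we assign the index
\[
u(k)=\begin{cases}
n-6-k&\text{if }1\leq k\leq5,\\
n-9-\lfloor k/2\rfloor&\text{if }6\leq k\leq29,\\
n+6-k&\text{if }30\leq k\leq n-1.
\end{cases}
\]
This function goes from $n-7$ down to $7$.
It is strictly decreasing, except that $u(k)=u(k+1)$ for $k\in E=\{6,8,\dots,28\}$.

\begin{prop}
\label{propSink}
Let $\mathcal C\subset\R^n$ be a non-empty open cone. The map $y/4$ has a model $g$ such that:
\begin{enumerate}
\item $\Lambda(g)$ has a Morse decomposition into flat hyperbolic sets,
and the index strictly increases along connecting orbits;
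\item one of these sets is an attractor of index $n-5$, and the others have index between $7$ and $n-7$;
\item every point outside $\mathcal C$ and far enough from the origin is in the basin of the attractor.
\end{enumerate}
\end{prop}

\begin{proof}
Take $d=n-5$, the model $G_2$ for $y/2$, and the filtration of Lemma \ref{lemBall}.
For $k\in E$, use the Whitney trick to attach the handles of degree $k+1$ away from those of degree $k$,
and drop $D_k$ from the filtration. Make the remaining terms trapping for $G_2$, and put $g=G_2^2$.
The attractor in $N$ is flat of index $n-5$.

Fix $k\in E$, and let $V=D_{k-1}$ and $V'=D_{k+1}$.
The quotient $V'/V$ is a wedge of spheres of dimensions $k$ and $k+1$.
The map induced by $G_2$ is multiplication by an even number in both homology groups,
and it has one more component, with entries in $\pi_{k+1}(S^k)=\Z/2$.
Therefore this component vanishes for $g$.

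Let $Y=V'\setminus g(\inte V)$.
Let $P$ be the image of the cores of degree $k+1$, and let $P'$ be the union of the co-cores of degree $k$.
The region $V'$ is $2$-connected and $g(V)$ is a thickened complex of codimension five.
So $Y$ and $Y\setminus P'$ are $2$-connected.
Up to homotopy, $Y$ is obtained from $Y\setminus P'$ by attaching $k$-cells.
By homotopy excision,
\[
\pi_{k+1}(Y,Y\setminus P')\cong\pi_{k+1}\Bigl(\bigvee S^k\Bigr).
\]
We have just seen that the discs of $P$ are zero in this group.
By Theorem \ref{thmHQ}, with $p=k+1$ and $p'=n-k$, we can isotope $g$ so that $P\cap P'=\emptyset$.
The images of the cores of degree $k$ miss the co-cores of degree $k+1$ by general position.

Doing this and applying Lemma \ref{lemFit} at each stage, in increasing order,
we get horseshoes of indices $k=2,\dots,n-4$.
Connecting orbits go from larger to smaller $k$ or to the attractor,
and none goes from $k+1$ to $k$ if $k\in E$.
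By Remark \ref{rmkAny} we replace the $k$-th horseshoe by a flat set of index $u(k)$.
By Remark \ref{rmkConley}, (1) and (2) hold.

For (3), note that the orbits coming from infinity form the manifold
$O=(\R^n\setminus0)/(y\sim y/4)\cong S^{n-1}\times S^1$.
Those that are not in the basin of the attractor form a compact set $K\subset O$.
Before the last replacement, $K$ is covered by the stable sets of the horseshoes,
so $\dim K\leq n-2$. Then $K$ does not locally separate $O$,
and it misses a smooth loop isotopic to a circle $\{\ast\}\times S^1$.
This remains true after the replacement, which is $C^0$-small.
The complement of a tube around this loop is isotopic into the image of $\mathcal C$ in $O$.
Lift this isotopy of $O$ to $\R^n\setminus0$, cut it off so that it is the identity on a large ball,
and conjugate $g$ by it. The result is a model satisfying (1), (2) and (3).
\end{proof}

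\subsection{Merging two degrees}
\label{secMer}

Let $X$ be a gradient-like vector field of a self-indexing Morse function on $M$,
along which the function decreases. So a zero of degree $k$ has index $k$.
For $k\in E$, let $\Gamma_k$ be the union of the zeros of degrees $k$ and $k+1$ and the trajectories
between them. We assume that these trajectories are transverse, so $\Gamma_k$ is a finite graph.

\begin{prop}
\label{propMer}
We can modify $X$, near the zeros of degrees $k$ and $k+1$ and between their levels,
so that its time-one map has the following property.
By an arbitrarily $C^0$-small isotopy supported near $\Gamma_k$,
the set $\Gamma_k$ can be replaced by a flat hyperbolic set of index $u(k)$.
\end{prop}

\begin{proof}
We will raise by one the index of the zeros of degree $k$,
in such a way that the connections stay transverse. Then we will apply Proposition \ref{propShift}.

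\emph{Step 1: a non-invertible model.}
Let $\tau\subset\C$ be the unit circle together with two tails $\tau_\pm$.
They come from infinity along two different rays $r_\pm$, with $|z|$ decreasing.
In $|z|\leq2$ they stay in a narrow sector and are transverse to the radii.
They merge smoothly into the circle at $z=1$, with $\tau_+$ turning counterclockwise and $\tau_-$ clockwise.
Take a smooth $\beta\colon\C\to\C$ such that:
\begin{itemize}
\item $\beta(z)=z/2$ for large $|z|$, and $|\beta(z)|<\max(|z|,2)$ for all $z$;
\item $\beta(z)=z^3/|z|^3$ on the annulus $Z=\{1/2\leq|z|\leq2\}$;
\item $\beta$ immerses each tail in $\tau$, running along that tail and then once around the circle.
\end{itemize}
Let $J=[-1,1]$ and consider in $\R\times\C$ the sets
\[
V_0=\{|x|\geq1\}\cup(J\times Z),\qquad V_1=\{|x|\geq1\}\cup(J\times\{|z|\leq2\}).
\]
The first has the homotopy type of $S^2$ and the second is contractible.
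Both are trapping for the map $(3x,\beta(z))$, which has degree $3$ on $V_0$.

We modify this map as follows.
Take a small disc $\Delta\subset(1/2,1)\times S^1$, in a sector away from the tails,
and a small round annulus $\Delta'\subset\inte\Delta$.
Map $\Delta'$ onto $J\times S^1$ by an expanding, orientation reversing, three-fold covering
that sends its outer boundary to $x=1$.
Send the rest of $\Delta$ into the half spaces $x>1$ and $x<-1$.
Extend this to be constant along the radial segments of $Z$.
The new map has degree $3-3=0$ on $V_0$.
So we can redefine it on $J\times\{|z|\leq1/2\}$ with values in $\inte V_0$.
In a thin collar outside $V_1$, away from the tails, return to $(3x,\beta(z))$ with values in $\inte V_1$.
Finally, in $|x|>1$, pass from $\beta$ to $z/2$.

We obtain a smooth map $b$ of $\R^3$ equal to $L_0(x,z)=(3x,z/2)$ outside a compact set.
Its bounded full orbits lie in $J\times S^1$. Near them $b$ collapses the radii and expands the cylinder.
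Also, $b$ restricted to $J\times\tau$ is a local diffeomorphism onto a sheet of $\R\times\tau$
at every point whose image has $|x|\leq1$.

\emph{Step 2: an invertible model.}
For $\epsilon>0$ small, consider the diffeomorphisms of $\R^3\times\R^3$
\[
g(p,w)=(b(p)-\epsilon w,\epsilon p),\qquad L(p,w)=(L_0p-\epsilon w,\epsilon p).
\]
The map $L$ is diagonalizable with positive eigenvalues.
It has an unstable line close to the $x$-axis and a stable eigenplane close to $\C$.
The map $gL^{-1}$ is the shear $(p,w)\mapsto(p+(b-L_0)(w/\epsilon),w)$.
Cutting off this shear for very large $|p|$ makes $g$ a model for $L$.
This does not change $\Lambda(g)$, because bounded orbits are pseudo-orbits of $L$
with jumps of a fixed size, and so they stay in a fixed ball.

On compact sets, $g$ is $C^1$-close to $(b(p),0)$.
By the persistence of invariant cone fields, $\Lambda(g)$ is hyperbolic of index $2$.
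Now let $r$ be a ray of the stable eigenplane close to $r_+$ or $r_-$,
and consider the half-plane spanned by $r$ and the unstable line.
Under $b$, the corresponding half-plane runs into $J\times S^1$ along $J\times\tau_\pm$, as an immersion.
Hence under $g$ the half-plane coming from infinity is transverse to the stable manifolds of $\Lambda(g)$.

The stable slices of $\Lambda(g)$ are totally disconnected,
since the set lies in a thin neighborhood of $J\times S^1$.
Its unstable slices have empty interior, since a large unstable disc leaves $|x|\leq1$.
Thus $\dim\Lambda(g)\leq1$, and the same bound holds for its stable set inside each half-plane.

\emph{Step 3: the hyperbolic set.}
Let $d=u(k)-k-1$; note that $d\geq1$.
Make $X$ linear near the zeros of degrees $k$ and $k+1$.
At a zero $p$ of degree $k+1$ let the time-one map have eigenvalues $2$ and $1/2$.
At a zero $q$ of degree $k$ let it be the product of $L$ and a map with eigenvalues $2$ and $1/2$.
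In each chart single out one coordinate with eigenvalue $2$ and $d+6$ coordinates with eigenvalue $1/2$,
and call them \emph{common}. There are enough coordinates because $u(k)\leq n-12$.

Changing $X$ between the two levels amounts to an isotopy of the attaching maps.
The attaching spheres meet the belt spheres in finitely many points.
We can move these points to any positions on both spheres.
We can also replace the germ of the attaching map at each of them by any germ with the same orientation
and the same intersection sign. So we can arrange that:
\begin{enumerate}
\item[(a)] near $\Gamma_k$ the flow is the product of the linear flow on the common coordinates and a
flow on the remaining ones;
\item[(b)] each trajectory from $p$ to $q$ arrives along a ray $r$ as in Step 2,
and near it $W^u(p)$ is the half space spanned by $r$ and the unstable space of $q$;
\item[(c)] $r$ is close to $r_+$ or to $r_-$ according to the sign of the trajectory.
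\end{enumerate}
Insert $g$ at every $q$. By (a), the new map has the form $f_0\times L'$ near $\Gamma_k$,
with $L'$ as in Proposition \ref{propSad}.
The set $\Gamma_k$ is replaced by $\Lambda_0\times\{0\}$, where $\Lambda_0$ consists of the points $p$,
the copies of $\Lambda(g)$, and the orbits between them.
For $f_0$, all these pieces have index $k$, and by (b) the connections are transverse.
Hence $\Lambda_0$ is hyperbolic. Its dimension is at most one and its stable rank is at least six.

\emph{Step 4: $\Lambda_0$ is straight.}
Form a branched manifold $\Sigma$ of dimension $k$ as follows.
At each $q$ take the product of $J\times\tau$ with the other unstable coordinates of $f_0$.
Along the tails, attach the parts of the unstable manifolds of the points $p$ that lie near $\Gamma_k$.
The set $\Lambda_0$ is close to $\Sigma$, and its unstable bundle projects isomorphically to $T\Sigma$.
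So it is enough to find a suitable frame of $T\Sigma$.
Near each $q$ use $\partial_x$, the unit tangent vector of $\tau$ that is counterclockwise on the circle,
and the other coordinate vectors. By (c), this frame extends over $\Sigma$.

The part of $\Sigma$ that stays in $\Sigma$ for one iterate has components of two kinds.
The \emph{main} ones have the homotopy type of $\Gamma_k$ with a circle attached at each $q$.
The others come from the annuli $\Delta'$.
We must compute the class of the derivative in $\pi_1(\GL_k)=\Z/2$ along their loops.
On the main components it is zero: near $q$ the derivative is a positive diagonal matrix,
and elsewhere the flow joins it to $I$, in a compatible way.
Along the core of $\Delta'$ it is one, because the polar frame of $\Delta'$ makes a full turn.

Now twist the frame by one full rotation along each circle of $\tau$.
Let $\phi(c)$ be the number of times, modulo $2$, that a loop $c$ goes around these circles.
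The class of the derivative along $c$ changes by $\phi(c)+\phi(f_0c)$.
For a circle of $\tau$ this is $1+3=0$.
For a loop of $\Gamma_k$ it is zero, since each passage through a point $q$ uses two tails
and each tail adds one turn.
For the core of $\Delta'$ it is $0+3=1$. So in the new frame all the classes vanish.

By Proposition \ref{propShift}, we can replace $\Lambda_0\times\{0\}$ by a flat hyperbolic set of index
$k+1+d=u(k)$.
\end{proof}

\section{Expansive diffeomorphisms}
\label{secExp}

In Section \ref{secMain} we put the previous results together,
and in Section \ref{secCor} we give some consequences.

\subsection{Existence}
\label{secMain}

\begin{thm}
\label{main}
Every closed parallelizable manifold of dimension $n\geq60$ admits a $C^\infty$ quasi-Anosov
diffeomorphism isotopic to the identity. In particular, it admits an expansive diffeomorphism.
\end{thm}

\begin{proof}
We can assume that $M$ is connected.
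Take a self-indexing Morse function with one minimum and one maximum,
and a gradient-like field $X$ modified as in Proposition \ref{propMer} for each $k\in E$.
Let the time-one map be $y/4$ near the sink, $4y$ near the source,
and linear with eigenvalues $2$ and $1/2$ near the zeros that are in no $\Gamma_k$.

Choose two disjoint non-empty open sets, each a union of trajectories from the source to the sink.
The first defines an open cone at the sink and the second defines one at the source.
Insert at the sink the model of Proposition \ref{propSink} for the first cone.
Insert at the source the inverse of the model for the second cone.
We get a Morse decomposition consisting of a repeller of index $5$, an attractor of index $n-5$,
and three families:
\begin{enumerate}
\item the other sets of the model at the source;
\item the graphs $\Gamma_k$, $k\in E$, and the remaining saddles of $X$;
\item the other sets of the model at the sink.
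\end{enumerate}
An orbit that starts in the first family and leaves the model at the source passes through the second
open set. So it ends in the attractor.
In the same way, an orbit that enters the model at the sink and ends in the third family
starts in the repeller. Thus there are no orbits between different families.

By Proposition \ref{propMer} and Remark \ref{rmkAny}, a $C^0$-small isotopy replaces each $\Gamma_k$,
and each remaining saddle of degree $k$, by a flat hyperbolic set of index $u(k)$.
In the second family connecting orbits decrease the degree, so now they strictly increase the index.
The index also strictly increases inside the other two families, by Proposition \ref{propSink}.
In all three families the indices lie between $7$ and $n-7$.
By Remark \ref{rmkConley} the resulting diffeomorphism is ordered.
It is isotopic to the identity and all its sets $\Lambda_u$ are flat.
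The result follows from Theorem \ref{thmFlat} and \cite{Ma}.
\end{proof}

\subsection{Consequences}
\label{secCor}

\begin{cor}
Every closed real hyperbolic manifold of odd dimension $n>60$ has a finite cover that admits an
expansive diffeomorphism isotopic to the identity.
\end{cor}

\begin{proof}
Some finite cover $M$ is stably parallelizable \cite{Su},
so $TM=c^*TS^n$ for a map $c\colon M\to S^n$.
By \cite{Lu}, an infinite finitely generated linear group has a subgroup of even index.
Passing to the corresponding cover, we can assume that $c$ has even degree.
For $n$ odd the class of $TS^n$ in $\pi_{n-1}(\mathrm{SO}(n))$ has order at most two.
So $TM$ is trivial and Theorem \ref{main} applies.
\end{proof}

\begin{cor}
For every $n\geq60$, every finitely presented group is the fundamental group of a closed $n$-manifold
with an expansive diffeomorphism isotopic to the identity.
\end{cor}

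\begin{proof}
Embed a presentation complex in $\R^{n-2}$ and let $W$ be the boundary of a regular neighborhood.
It is stably parallelizable and has the given fundamental group.
Apply Theorem \ref{main} to the parallelizable manifold $W\times S^3$.
\end{proof}

\begin{cor}
If $M$ is a closed parallelizable manifold of dimension at least $60$,
then $M\times S^1$ admits a smooth expansive flow having $M\times\{\ast\}$ as a global cross section.
\end{cor}

\begin{proof}
Take the suspension of the diffeomorphism of Theorem \ref{main}.
It is expansive by \cite{BW}, and the mapping torus is a product.
\end{proof}

\end{document}
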